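\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}
\newtheorem{ques}{Question}
\newtheorem{exa}{Example}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Tc}{\mathcal T}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Ac}{\mathcal A}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}

\title[Slow or minimal dynamics and the Lagrangian property]{Does slow or minimal dynamics make an invariant submanifold Lagrangian?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Lc$ be a $d$-dimensional invariant submanifold of a symplectic dynamics on a $2d$-dimensional cotangent bundle. We ask which properties of the restricted dynamics force $\Lc$ to be Lagrangian, and obtain three results.
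\begin{enumerate}
\item Minimality does not. For every $d\geq 6$, a smooth symplectic diffeomorphism of $T^*\T^d$, homotopic to the identity, acts minimally on a smooth non-Lagrangian graph. This answers a question of Herman.
\item For a Tonelli flow, if $\Lc$ is a topological manifold with no conjugate points and $\int_0^\infty \mathrm{Lip}(\varphi_{t|\Lc})^{-2}dt=\infty$, then $\Lc$ is $C^1$ and Lagrangian, and it is a graph when the base is a torus. This strengthens a theorem of Arnaud.
\item If $\Lc$ is $C^1$, has no conjugate points and carries an invariant probability of full support, then sublinear growth of the derivative is enough. This rate is sharp.
\end{enumerate}
\end{abstract}

\maketitle

\section{Introduction}

K.A.M. tori are Lagrangian, and Herman \cite{He} showed that their dynamics is responsible for this. In an exact symplectic $2d$-manifold, a $C^1$ invariant $d$-torus whose dynamics is $C^1$-conjugate to an ergodic rotation is Lagrangian. Such a dynamics has two features: all its orbits are dense, and its iterates have bounded derivatives. We examine them separately. The first one is the subject of a question of Herman (\cite{He}, see \cite[Question 1]{Ar14}).

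\begin{ques}[M.~Herman]\label{Q}
A symplectic diffeomorphism of $T^*\T^d$, homotopic to the identity, acts minimally on an invariant $C^1$ torus that is homotopic to the zero section. Must this torus be Lagrangian?
\end{ques}

This is true for $d\leq 2$. For $d=3$, Arnaud \cite{Ar14} proved it for $C^2$ tori that contain a closed characteristic and on which the iterates are equilipschitz. For conformally symplectic maps with ratio different from $1$, Arnaud and F\'ejoz \cite{AF} proved that minimal invariant $C^3$ submanifolds are isotropic. We know of no earlier answer to question \ref{Q} in any dimension $d\geq3$. We show that the answer is negative in general.

\begin{theorem}\label{TA}
For every $d\geq 6$, there are a $C^\infty$ exact symplectic diffeomorphism $F$ of $T^*\T^d$, homotopic to the identity, and a $C^\infty$ graph $\Tc\subset T^*\T^d$ such that:
\begin{itemize}
\item $F(\Tc)=\Tc$ and $F_{|\Tc}$ is minimal;
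\item the restriction of the symplectic form to $\Tc$ has rank $2$ at every point;
\item $F^{n_k}_{|\Tc}\to\mathrm{Id}$ in the $C^\infty$ topology for some sequence $n_k\to+\infty$.
\end{itemize}
\end{theorem}

The kernel of a closed $2$-form of constant rank is integrable, and we call its leaves the \emph{leaves of the form}. The main step towards theorem \ref{TA} is the following.

\begin{theorem}\label{TB}
There is a $C^\infty$ exact $2$-form on $\T^5$ that has rank $2$ everywhere and all of whose leaves are dense.
\end{theorem}

\begin{remark}\begin{enumerate}
\item Question \ref{Q} remains open for $d=3,4,5$.
\item On other manifolds such forms are classical: horocycle flows provide them. The difficulty is to obtain a torus. We start from a geodesic flow on $\T^2$ and attach handles to the leaves along the Birkhoff annuli \cite{Bi} of some closed geodesics. These handles are twisted by the monodromy of a fibered knot, so they do not change the homotopy type of the total space. We then insert holonomy along them. Killing homology by a monodromy without invariant classes is a familiar device in knot theory, see for example \cite{CS}.
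\item We pass from theorem \ref{TB} to theorem \ref{TA} by the method of Anosov and Katok \cite{AK}, in the form given by Fathi and Herman \cite{FH}.
\end{enumerate}\end{remark}

We now turn to the size of the derivatives. Let $M$ be a closed connected $d$-manifold, $\pi:T^*M\to M$ the projection, $V=\ker D\pi$ the vertical bundle and $\lambda$ the Liouville form. We fix Riemannian metrics on $M$ and $T^*M$.

\begin{definition}
A $C^2$ function $H:T^*M\to\R$ is \emph{Tonelli} if it is superlinear in the fibers and its fiberwise Hessian $H_{pp}$ is positive definite. Its flow is denoted by $(\varphi_t)$. An invariant set $\Lc$ has \emph{no conjugate points} if $D\varphi_tV(x)\cap V(\varphi_tx)=\{0\}$ for all $x\in\Lc$ and $t\neq0$.
\end{definition}

The main theorem of \cite{Ar14} (Theorem 1.3 there) concerns a Lipschitz invariant $d$-dimensional submanifold with no conjugate points. If the restricted flow is equilipschitz along a sequence of times tending to $+\infty$ and along another tending to $-\infty$, then the submanifold is $C^1$ and Lagrangian. We remove the Lipschitz regularity and the hypothesis on negative times, and we let the Lipschitz constants tend to infinity.

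\begin{theorem}\label{TC}
Let $\Lc\subset T^*M$ be a closed connected topological $d$-manifold that is invariant by a Tonelli flow and has no conjugate points. Let $\ell(t)$ be the Lipschitz constant of $\varphi_{t|\Lc}$, and assume that
$$\int_0^{+\infty}\frac{dt}{\ell(t)^2}=+\infty.$$
Then $\Lc$ is a $C^1$ Lagrangian submanifold and $\pi_{|\Lc}$ is a covering map. If moreover $\pi^*:H^1(M,\R)\to H^1(\Lc,\R)$ is onto, which is always the case for $M=\T^d$, then $\Lc$ is the graph of a closed $C^1$ one-form.
\end{theorem}

The hypothesis holds if $\ell(t)=O(\sqrt{t\log t})$. It also holds if $\ell$ is bounded along a sequence $t_n\to+\infty$, because $\ell$ is then bounded on $\bigcup[t_n,t_n+1]$. For $C^1$ submanifolds, pointwise hypotheses suffice, and recurrence allows much faster growth.

\begin{theorem}\label{TD}
Let $\Lc\subset T^*M$ be a closed connected $C^1$ submanifold of dimension $d$ that is invariant by a Tonelli flow and has no conjugate points. Assume one of the following:
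\begin{enumerate}
\item[(i)] for $x$ in a dense subset of $\Lc$, every $v\in T_x\Lc\setminus\{0\}$ satisfies $\int_{\R}\|D\varphi_tv\|^{-2}dt=+\infty$;
\item[(ii)] there is an invariant probability $\mu$ with support $\Lc$ such that, for $\mu$-almost every $x$, $\|D\varphi_{t|T_x\Lc}\|=o(|t|)$ as $t\to\pm\infty$.
\end{enumerate}
Then the conclusions of theorem \ref{TC} hold.
\end{theorem}

\begin{remark}\begin{enumerate}
\item Hypothesis (i) is weaker than that of \cite[Theorem 1.4]{Ar14}, where each vector stays bounded along a sequence of times.
\item In (ii), $o(|t|)$ cannot be replaced by $O(|t|)$. The graph of $(\cos2\pi\theta_3,\sin2\pi\theta_3,0)$, from \cite[Proposition 1]{Ar14}, is invariant by the flat geodesic flow of $\T^3$, has no conjugate points and is not Lagrangian. Its flow preserves Lebesgue measure and has linear growth. We do not know whether the rate in theorem \ref{TC} is optimal.
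\item The graph theorems of \cite{He,BP,Ar10,DR} assume that $\Lc$ is Lagrangian. In \cite{Ar12}, zero Lyapunov exponents give almost everywhere regularity of the support of a minimizing measure. The example in the previous item shows that zero exponents do not make an invariant submanifold Lagrangian.
\end{enumerate}\end{remark}

In \cite{Ar14} the graph property is asserted for every closed $M$, through Proposition 3 of that paper. Some topological hypothesis is in fact needed.

\begin{exa}
Let $M$ be the flat Klein bottle, the quotient of $\T^2$ by $(\theta_1,\theta_2)\mapsto(\theta_1+\frac12,-\theta_2)$. The image of $\T^2\times\{(0,1)\}$ in $T^*M$ is an embedded Lagrangian torus with no conjugate points, on which the geodesic flow is a translation flow. It covers $M$ twice.
\end{exa}

Finally, the absence of conjugate points cannot be traded for minimality.

\begin{proposition}\label{PE}
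For every $d\geq7$, some $C^\infty$ Tonelli flow of $T^*\T^d$ has a $C^\infty$ invariant non-Lagrangian graph $\Tc$ on which it is minimal, with $\varphi_{t_k|\Tc}\to\mathrm{Id}$ in the $C^\infty$ topology for some sequence $t_k\to+\infty$.
\end{proposition}

\subsection{Structure of the article}
Theorem \ref{TB} is proved in section \ref{S2}. In section \ref{S3} we deduce theorem \ref{TA} and proposition \ref{PE}. Section \ref{S4}, which is independent of the previous two, contains the proofs of theorems \ref{TC} and \ref{TD}.

\section{Proof of theorem \ref{TB}}\label{S2}

In this section all the objects are $C^\infty$, $\T=\R/\Z$, and $D$ is the closed unit disc of $\R^2$.

\subsection{A geodesic flow}\label{ss21}

\begin{lemma}\label{Lgeo}
There are a Riemannian metric on $\T^2$ and finitely many closed geodesics, not necessarily simple, such that:
\begin{enumerate}
\item[(a)] the curvature is $-1$ near each of them;
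\item[(b)] for each of them, the loop $t\mapsto\dot\gamma(t)$ is contractible in the unit tangent bundle;
\item[(c)] every complete geodesic crosses one of them transversally.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Gamma$ be the commutator subgroup of $PSL(2,\Z)$, so that $\Sigma=\mathbb H^2/\Gamma$ is a once-punctured torus. The group $\Gamma'=[\Gamma,\Gamma]$ is normal in $PSL(2,\Z)$ and non-trivial, so its limit set is the whole circle. Let $\iota\in PSL(2,\Z)$ be the half-turn about $i$.

For $g\in\Gamma'\setminus\{1\}$, the element $g\iota g^{-1}\iota$ belongs to $\Gamma'$ and is a translation along the line through $i$ and $g(i)$. It defines a null-homologous closed geodesic $\gamma_g$ of $\Sigma$, which becomes contractible when the puncture is filled. The map $\iota$ induces an orientation preserving diffeomorphism of the filled torus that reverses $\gamma_g$. Hence the rotation number of a lift of $\gamma_g$ to the plane equals its opposite and is zero. This gives (b) for $\gamma_g$.

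The lines through $i$ and $g(i)$ have a dense set of directions at $i$. Every geodesic arc of $\Sigma$ has a lift whose line avoids $i$, so it is crossed transversally by some $\gamma_g$. Write the metric of the cusp as $d\rho^2+e^{2\rho}dx^2$, $\rho<\rho_0$, and let $K$ be the complement of the cusp. By compactness, finitely many $\gamma_g$ suffice to cross transversally every geodesic arc of length $1$ that starts in $K$.

Choose $\rho_1<\rho_0-1$ such that these curves avoid $\{\rho\leq\rho_1\}$. In that region, replace $e^\rho$ by a function with positive derivative that closes the cusp into a smooth disc, with center at $\rho=\rho_*$. The function $(\rho-\rho_*)^2$ has positive definite Hessian on $\{\rho\leq\rho_0\}$. So every complete geodesic of the new metric meets $K$, and (c) follows.
\end{proof}

We identify the unit tangent bundle with $\T^3$. Let $\alpha$ be its contact form and $X$ the geodesic vector field, which spans $\ker d\alpha$.

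Let $\gamma$ be one of the geodesics of the lemma, with length $L$. In Fermi coordinates the metric is $dr^2+\cosh^2r\,dt^2$ for $|r|\leq\varepsilon$, $t\in\R/L\Z$. Let $\theta$ be the angle of a unit vector with $\partial_t$. We obtain an immersion into $\T^3$ of
$$P=C\times\R/L\Z,\qquad\text{where } C=\{(r,\theta)\in[-\varepsilon,\varepsilon]\times\R/2\pi\Z\}.$$
The function $q=\cosh r\cos\theta$ is a first integral, $\dot r=\sin\theta$, and
\begin{equation}\label{E1}
\alpha=q\,dt+\sin\theta\,dr,\qquad d\alpha=dq\wedge dt+\cos\theta\,d\theta\wedge dr.
\end{equation}
The annulus $\{r=0,\ 0<\theta<\pi\}$ is transverse to $X$. The orbits through it have $|q|<1$, so they cross $P$ from $r=-\varepsilon$ to $r=\varepsilon$ with $\sin\theta>0$.

By (c), every orbit of $X$ meets such an annulus, for a suitable choice of $\gamma$ and of the sign of $r$. By compactness we can choose finitely many triples $(\gamma_j,R_j,U_j)$, where the same geodesic may be repeated, such that:
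\begin{itemize}
\item $R_j$ is a closed rectangle in Darboux coordinates for $d\alpha$ on the annulus of $\gamma_j$, and $U_j$ is an open rectangle with $\overline{U_j}\subset\mathrm{int}\,R_j$;
\item every orbit of $X$ meets some $U_j$.
\end{itemize}

By general position, there are contractible loops $y_j$ in $\T^2$ such that the curves $(\gamma_j(t),y_j(t))$ are embedded and disjoint in $\T^2\times\T^2$. For small $\varepsilon$, the maps
$$P_j\times D\to\T^3\times\T^2=\T^5,\qquad(p,y)\mapsto(p,\,y_j(t)+\varepsilon y)$$
are then disjoint embeddings, and we identify $P_j\times D$ with its image. It is a tubular neighborhood of a $2$-torus, which has codimension $3$. So removing the interiors of the $P_j\times D$ does not change the fundamental group. Using (b) we get:
\begin{equation}\label{E2}
\text{the $t$-circles of $\partial(P_j\times D)$ are contractible in }\T^5\setminus\textstyle\bigcup_i\mathrm{int}(P_i\times D).
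\end{equation}

\subsection{A loop of functions built from a fibered knot}

We write the points of $\R^3$ as $x=(y,\zeta)$, with $y=(y_1,y_2)$.

\begin{lemma}\label{Lknot}
There is a smooth family $(g_u)_{u\in\T}$ of functions on $\R^3$ such that:
\begin{enumerate}
\item[(a)] $g_u(x)=\zeta$ for $|x|\geq\frac12$, and $0$ is a regular value of $g_u$;
\item[(b)] each $E^\pm_u=\{\pm g_u\geq0\}$ is a handlebody of genus $4$ with one boundary point removed, with boundary $S_u=\{g_u=0\}$;
\item[(c)] each of the subsets $E^\pm=\bigcup_uE_u^\pm\times\{u\}$ and $S=\bigcup_uS_u\times\{u\}$ of $\R^3\times\T$ becomes contractible when a disc is glued along $\{(1,0,0)\}\times\T$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $z^2+w^5$ defines an open book on $S^3$ whose binding is a knot and whose pages have genus $2$ \cite{Mi}. Send a point of the binding to infinity, using a chart in which this function is linear, and multiply by a positive function. We get $\Psi:\R^3\to\mathbb C$, equal to $y_1+i\zeta$ for $|x|\geq\frac12$, with $0$ as a regular value. Its zero set $k\cong\R$ is the knot, and $\arg\Psi$ is the fibration of $\R^3\setminus k$ by the pages.

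Let $\rho_u$ be the rotation about the $y_2$-axis that multiplies $y_1+i\zeta$ by $e^{2\pi iu}$, and set
$$g_u=\mathrm{Im}\big(e^{-2\pi iu}\,\Psi\circ\rho_u\big).$$
Then (a) holds. The surface $S_u$ is the union of two opposite pages, and each of its sides is a thickened page. This gives (b).

For (c), change variables by $(x,u)\mapsto(\rho_ux,u)$. The sets are now defined by the sign of $\mathrm{Im}(e^{-2\pi iu}\Psi(x))$, and the marked circle goes once around $k$. A knot complement with a disc glued along a meridian is simply connected and acyclic, hence contractible. The interior of $E^\pm$ fibers over $\R^3\setminus k$ with intervals as fibers, which settles the case of $E^\pm$.

The set $S$ is the union of $S'$ and $S''$, defined by the two signs of $\mathrm{Re}(e^{-2\pi iu}\Psi(x))$, with the marked circle in $S'$. Each is homotopy equivalent to the knot complement. They meet along $k\times\T$, whose core is a meridian of both. After gluing the disc, $S'$ is contractible. Collapsing it leaves $S''/(k\times\T)$, which is contractible too.
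\end{proof}

We fix $\delta\in(0,1)$ such that $[-\delta,\delta]$ consists of regular values of all the $g_u$, and $c\geq1$ such that $|g_u|<c$ on $\{|x|\leq\frac12\}$. Intersecting $S_u$ or $E_u^\pm$ with $\{|y|\leq1,\ |\zeta|\leq c\}$ only removes a standard neighborhood of the missing point. We call the result \emph{truncated}.

\subsection{The surgery}\label{ss23}

We fix $j$ and omit it from the notation. Let $r_0=\varepsilon/3$, $a=\cosh r_0$ and $a'=\cosh2r_0$. We split $C$ into $C_0=\{|r|\leq r_0\}$ and $C_\pm=\{\pm r\geq r_0\}$. Let
$$\sigma=\psi(r)\sin\theta,$$
where $\psi$ is even and positive, $\psi'>0$ on $(0,\varepsilon]$, $\psi(r_0)\leq\delta$, and $\psi(\varepsilon)$ is so large that
\begin{equation}\label{E3}
|\sigma|>c\quad\text{on }\{|r|=\varepsilon,\ |q|\leq a'\}.
\end{equation}
The map $(q,\sigma)$ is a diffeomorphism from each of $C_\pm$ onto the region between two concentric ellipses. We write the inner one as $|\sigma|=\sigma_1(q)$, $|q|\leq a$, and the outer one as $|\sigma|=\sigma_2(q)$.

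On $C_\pm$, write $\cos\theta\,d\theta\wedge dr=m(q,\sigma)\,dq\wedge d\sigma$, extend $m$ to the plane and integrate it in $\sigma$. This gives a function $\kappa$ on $C_+\cup C_-$ with $\cos\theta\,d\theta\wedge dr=dq\wedge d\kappa$. Extend $\kappa$ to $C$ and set $u=(t+\kappa)/L\in\T$. This identifies $P$ with $C\times\T$, and \eqref{E1} becomes
\begin{equation}\label{E4}
d\alpha=L\,dq\wedge du\quad\text{over }C_\pm.
\end{equation}
So over $C_\pm$ the orbits of $X$ are the segments on which $q$ and $u$ are constant.

Let $\chi:\R\to[0,1]$ equal $1$ for $|q|\leq a$ and $0$ for $|q|\geq a'$. Put $g(x,q,u)=\chi(q)g_u(x)+(1-\chi(q))\zeta$ and
$$Z=\big\{(b,u,y,\zeta)\in C\times\T\times D\times\R\ ;\ g(y,\zeta,q(b),u)=\sigma(b)\big\}.$$
This is a compact $5$-manifold with corners, with the following description.
\begin{enumerate}
\item[(Z1)] Over $C_0$ we have $g=g_u$ and $|\sigma|\leq\delta$. So $Z\to P$ is a fiber bundle there, with a truncated $S_u$ as fiber.
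\item[(Z2)] Over $C_\pm$ the equation gives $\sigma$ as a function of $(y,\zeta,q,u)$, so these are coordinates on $Z$. If $|q|\geq a$, the preimage of the orbit segment $|\sigma|\leq\sigma_2(q)$ is the cylinder $D\times[-\sigma_2,\sigma_2]$. If $|q|\leq a$, the preimages of the segments $[\sigma_1,\sigma_2]$ and $[-\sigma_2,-\sigma_1]$ are diffeomorphic to the truncated $E_u^+$ and $E_u^-$.
\item[(Z3)] Near $\partial(P\times D)$ the equation reduces to $\zeta=\sigma$. So the map $Z\to P\times D$ that forgets $\zeta$ is a diffeomorphism over a neighborhood of the boundary.
\end{enumerate}
In (Z2) and (Z3) we used \eqref{E3} and the fact that $g=\zeta$ wherever $|g|\geq c$.

By (Z3), we can replace each $P_j\times D\subset\T^5$ by $Z_j$. We get a closed $5$-manifold $N$ and a smooth map $\Phi:N\to\T^5$. Let $\varpi:N\to\T^3$ be $\Phi$ followed by the projection, and let
$$\Omega_0=\varpi^*d\alpha.$$

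\begin{lemma}\label{Lleaves}
The exact form $\Omega_0$ has rank $2$ everywhere. Moreover, for each $j$ there is an embedded product $Y_j\times R_j\subset Z_j$ such that:
\begin{enumerate}
\item[(a)] on $Y_j\times R_j$, $\Omega_0$ is the pull-back of the area form of $R_j$;
\item[(b)] $Y_j$ is a compact connected $3$-manifold whose interior contains four disjoint two-sided $2$-spheres with connected complement;
\item[(c)] every leaf of $\Omega_0$ contains $Y_j\times\{z\}$ for some $j$ and some $z\in U_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $\varpi$ is a submersion outside the $Z_j$ and over $C_0$. Over $C_\pm$ we have $\Omega_0=L\,dq\wedge du$ by \eqref{E4}, and $q,u$ belong to a coordinate system of $Z$. So $\Omega_0$ has rank $2$, and its leaves are the connected components of the preimages of the orbits of $X$.

These preimages are connected. Indeed, the part outside the interiors of the $Z_j$ is connected, since its fibers are tori with finitely many disjoint discs removed. By (Z1) and (Z2), every point of $Z_j$ is joined to $\{|y|=1\}$ inside its leaf.

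For $z\in R_j$, consider the orbit segment through $z$ that crosses $P_j$, and its preimage in $Z_j$. These preimages form a fiber bundle over $R_j$, which is a product $Y_j\times R_j$. This gives (a), and (c) follows from the choice of the $U_j$.

Along such a segment $|q|<1$ and $\sigma>0$. So $Y_j$ consists of two truncated handlebodies $E^+_u$, one at each end, joined by a product over $C_0$. The identification of the two boundary surfaces comes from an isotopy of level sets $\{g_u=\sigma\}$, so it extends to the handlebodies. Hence $Y_j$ is the double of the truncated $E_u^+$ along the truncated $S_u$. The doubles of four meridian discs are the spheres required in (b).
\end{proof}

\subsection{The new manifold is a homotopy torus}

\begin{lemma}\label{Lhom}
The map $\Phi:N\to\T^5$ is a homotopy equivalence.
\end{lemma}

\begin{proof}
The set $C\times\T\times\{y=(1,0)\}$ lies in the common boundary of $Z$ and $P\times D$. Glue $C\times D$ to both spaces along it, identifying $\partial D$ with $\T$, and denote the results with a hat. Both $\widehat Z$ and $\widehat{P\times D}$ project to $C$. The second projection is a homotopy equivalence, and we claim that the first one is too.

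Cut $C$ along the circles $r=\pm r_0$, the segments $q=\pm a$ of $C_+$ and $C_-$, and the segments $\theta=0,\pi$ of $C_0$. This makes $C$ a regular cell complex. By (Z1)--(Z3), the part of $Z$ over a closed cell $e$ is homotopy equivalent to:
\begin{itemize}
\item $S$, if $e\subset C_0$;
\item $\T$, if $e\subset\partial C$ or if $e$ is one of the $2$-cells $\{q\geq a\}$, $\{q\leq-a\}$ of $C_\pm$;
\item $E^+$ or $E^-$, if $e$ is one of the other $2$-cells of $C_\pm$ or an edge contained in $\{q=\pm a\}$.
\end{itemize}
In each case the glued part amounts to one disc attached along the marked circle. By lemma \ref{Lknot}(c), the part of $\widehat Z$ over every closed cell is contractible. The claim follows by induction on the cells, using the gluing lemma for homotopy equivalences.

Thus $\widehat Z\to\widehat{P\times D}$ is a homotopy equivalence that is the identity on the boundary and on the glued part. Do this for all $j$. The gluing lemma shows that $\Phi$ extends to a homotopy equivalence $\widehat N\to\widehat{\T^5}$.

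By \eqref{E2}, the discs were glued along circles that are contractible both in $N$ and in $\T^5$. So the fundamental groups did not change, and $\Phi$ induces an isomorphism on $\pi_1$. With coefficients in $\Z[\pi_1]$, excision gives $H_*(\widehat N,N)\cong H_*(\widehat{\T^5},\T^5)$. By the five lemma, $\Phi$ induces an isomorphism on the homology of the universal covers. Whitehead's theorem concludes.
\end{proof}

\subsection{Making the leaves dense}

Fix $j$, and let $dz_1\wedge dz_2$ be the area form of $R_j$. Choose small numbers $0<\tau'<\tau$ with irrational ratio, such that the sides of $U_j$ are longer than $2\tau$. Choose functions $K_1,\dots,K_4$ with compact support in $\mathrm{int}\,R_j$ whose Hamiltonian time-one maps $\phi_1,\dots,\phi_4$ agree on $U_j$ with the translations by $(\tau,0)$, $(\tau',0)$, $(0,\tau)$, $(0,\tau')$.

Take disjoint collars $S^2\times[0,1]$ of the four spheres of $Y_j$, with coordinate $s\in[0,1]$. The complement $Y_j^\circ$ of the open collars is connected. Let $\beta$ be a function with support in $(0,1)$ and integral $1$. On the product of the $i$-th collar with $R_j$, replace $\Omega_0$ by
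$$\Omega=\Omega_0+d\big(K_i\,\beta(s)\,ds\big)=dz_1\wedge dz_2+\beta(s)\,dK_i\wedge ds.$$
Doing so for all $i$ and $j$, we obtain an exact form $\Omega$ on $N$. It has rank $2$, since in the collars it is a non-vanishing $2$-form in three variables. In the $i$-th collar, its leaves join $S^2\times\{0\}\times\{z\}$ to $S^2\times\{1\}\times\{\phi_i(z)\}$.

So a leaf of $\Omega$ that contains $Y_j^\circ\times\{z\}$ also contains all the $Y_j^\circ\times\{\phi_i^{\pm1}(z)\}$. Starting from $z\in U_j$, the steps $\pm\tau$ and $\pm\tau'$ can be ordered so as to reach every point of $U_j\cap(z+(\tau\Z+\tau'\Z)^2)$ without leaving $U_j$. This set is dense in $U_j$.

A leaf of $\Omega_0$ stays connected when the open collars are removed, because the $Y_j^\circ$ are connected. Every leaf of $\Omega$ contains what remains of some leaf of $\Omega_0$. By lemma \ref{Lleaves}(c), it contains some $Y_j^\circ\times\{z\}$ with $z\in U_j$, and so its closure contains $Y_j^\circ\times U_j$.

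Thus the closure of every leaf is a neighborhood of one of the points of that leaf, and therefore of all of them. Applying this to all the leaves in the closure of a given leaf, we see that this closure is open. As $N$ is connected, every leaf of $\Omega$ is dense.

Hsiang and Shaneson \cite{HS} proved that a closed PL manifold homotopy equivalent to $\T^n$, $n\geq5$, has a finite cover that is PL homeomorphic to $\T^n$. In dimension $5$, PL homeomorphic smooth manifolds are diffeomorphic \cite{HM}. So by lemma \ref{Lhom}, $N$ has a finite cover diffeomorphic to $\T^5$. This cover is regular, since $\pi_1(N)$ is abelian.

Lift $\Omega$ to this cover, and take a minimal non-empty closed union of leaves. It projects onto $N$, so its images by the deck transformations cover $\T^5$. They are finitely many closed sets, pairwise equal or disjoint. By connectedness they all equal $\T^5$, so all the lifted leaves are dense. This proves theorem \ref{TB}.\qed

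\section{Proof of theorem \ref{TA} and proposition \ref{PE}}\label{S3}

Write $\T^d=\T^5\times\T^k$ with $k\geq1$, and pull back to $\T^d$ the form $\Omega=d\nu$ of theorem \ref{TB} and its primitive $\nu$. Let $\Gc$ be the group generated by the time-one maps of the vector fields of $\T^d$ that lie in $\ker\Omega$. Every $h\in\Gc$ is isotopic to the identity, and $h^*\nu-\nu$ is exact by Cartan's formula. The translations $R_a$ of the factor $\T^k$ belong to $\Gc$.

\begin{lemma}\label{Lconj}
Let $W\subset\T^d$ be open and non-empty, and let $\Lambda$ be a proper closed subgroup of $\T^k$. There is $h\in\Gc$ that commutes with $R_a$ for all $a\in\Lambda$ and such that every torus $h(\{z\}\times\T^k)$ meets $W$.
\end{lemma}

\begin{proof}
Let $W_1\times W_2\subset W$ be a non-empty open product. Since the leaves are dense, each point of $\T^5$ is sent into $W_1$ by the time-one map of some vector field tangent to the leaves. By compactness, finitely many fields $X_1,\dots,X_n$ suffice.

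Let $\chi:\T^k\to\T$ be a non-trivial character that vanishes on $\Lambda$. Choose $\theta_1,\dots,\theta_n\in W_2$ with distinct images by $\chi$, and functions $b_i$ on $\T$ with $b_i(\chi(\theta_j))=\delta_{ij}$. Take for $h$ the time-one map of $\sum_ib_i(\chi(\theta))X_i(z)$.
\end{proof}

\subsection{Proof of theorem \ref{TA}}
Let $\Ac$ be the closure in $\mathrm{Diff}^\infty(\T^d)$ of $\{hR_ah^{-1};\ h\in\Gc,\ a\in\T^k\}$. It is a Baire space, in which the conjugates with $a$ of finite order are dense. For a non-empty open set $W$, let $O_W$ be the set of the $f\in\Ac$ all of whose orbits meet $W$. It is open, by compactness of $\T^d$.

Let $a$ have finite order and let $h_0\in\Gc$. Apply lemma \ref{Lconj} to $h_0^{-1}(W)$ and to the group generated by $a$. If $a'$ defines a minimal translation of $\T^k$, then $h_0hR_{a'}h^{-1}h_0^{-1}\in O_W$. As $a'\to a$, this map tends to $h_0R_ah_0^{-1}$. So $O_W$ is dense.

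For each $m\geq1$, the set of the $f\in\Ac$ such that some $f^n$ with $n\geq m$ is at $C^\infty$ distance less than $1/m$ from the identity is also open and dense. By Baire's theorem, some $f\in\Ac$ is minimal and satisfies $f^{n_k}\to\mathrm{Id}$ with $n_k\to+\infty$. As a limit of elements of $\Gc$, $f$ is isotopic to the identity and $f^*\nu-\nu$ is exact. Define
$$F(q,p)=\Big(f(q),\ \nu(f(q))+{}^tDf(q)^{-1}\big(p-\nu(q)\big)\Big).$$
Then $F^*\lambda=\lambda+\pi^*(f^*\nu-\nu)$. So $F$ is exact symplectic, and it is homotopic to the identity. It preserves the graph $\Tc$ of $\nu$ and acts on it as $f$. The restriction of $d\lambda$ to $\Tc$ is $d\nu=\Omega$, which has rank $2$.\qed

\subsection{Proof of proposition \ref{PE}}
Now $k\geq2$. We repeat the previous argument in the $C^\infty$ closure of the set of vector fields $h_*a$, where $h\in\Gc$ and $a\in\R^k$ is a constant field on $\T^k$. A rational $a$ generates a proper closed subgroup of $\T^k$, so lemma \ref{Lconj} applies. We obtain a vector field $Y$ with $i_Yd\nu=0$ whose flow is minimal and tends to the identity along a sequence $t_k\to+\infty$.

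As in Ma\~n\'e's construction \cite{Ma}, let
$$H(q,p)=\tfrac12\|p-\nu(q)\|^2+\langle p-\nu(q),Y(q)\rangle.$$
This Hamiltonian is Tonelli. On the graph of $\nu$, Hamilton's equations give $\dot q=Y$ and
$$\frac{d}{dt}\big(p_i-\nu_i(q)\big)=\sum_jY^j(\partial_i\nu_j-\partial_j\nu_i)=0.$$
So this non-Lagrangian graph is invariant and carries the flow of $Y$.\qed

\section{Proof of theorems \ref{TC} and \ref{TD}}\label{S4}

\subsection{The Green bundles}
Let $\Lc$ be a compact invariant set with no conjugate points. We use the following facts from \cite{CI,Ar08}. For $x\in\Lc$, the limits
$$G_-(x)=\lim_{T\to+\infty}D\varphi_{-T}V(\varphi_Tx),\qquad G_+(x)=\lim_{T\to+\infty}D\varphi_{T}V(\varphi_{-T}x)$$
exist. They define measurable invariant Lagrangian bundles, whose angle with $V$ is bounded from below on $\Lc$. Replacing $H(q,p)$ by $H(q,-p)$ reverses time and exchanges the two bundles.

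For $v\in T_x(T^*M)$, let $\xi(v)=D\pi v$. Let $\eta(v)\in V(x)\cong T^*_{\pi(x)}M$ be the vertical component of $v$ in the splitting $G_-\oplus V$. We write $\xi_t=\xi(D\varphi_tv)$, $\eta_t=\eta(D\varphi_tv)$ and
$$Q(t)=\langle\eta_t,\xi_t\rangle.$$

In a chart, $G_-$ is the graph of a symmetric matrix $S_t$ along the orbit. Since $G_-$ is invariant, the linearized equations read
$$\dot\xi=A\xi+H_{pp}\eta,\qquad\dot\eta=-{}^tA\eta,\qquad\text{with }A=H_{pq}+H_{pp}S_t.$$
So $\eta_t=B_t(x)\eta_0$ for an invertible linear cocycle $B$, and for two vectors $v,v'$,
\begin{equation}\label{E5}
\frac d{dt}\langle\eta'_t,\xi_t\rangle=H_{pp}(\eta'_t,\eta_t).
\end{equation}
Fix $c_0>0$ with $H_{pp}\geq c_0$ on $\Lc$. Then $\dot Q\geq c_0\|\eta_t\|^2$.

Arnaud's dynamical criterion \cite{Ar08} says that $\|\xi_t\|\to\infty$ when $v\notin G_-$. The next lemma is a quantitative version. It is a vector form of the classical characterization of principal solutions \cite[Ch.~XI]{Ha}; for the use of monotone quadratic forms, see \cite{Wo}.

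\begin{lemma}\label{LQ}
\begin{enumerate}
\item[(a)] If $Q(T)>0$, then $\int_T^{+\infty}\|\xi_t\|^{-2}dt\leq 1/(c_0Q(T))$. If $Q(T)<0$, then $\int_{-\infty}^{T}\|\xi_t\|^{-2}dt\leq 1/(c_0|Q(T)|)$.
\item[(b)] If $v\notin G_-(x)$, then $\int_0^{+\infty}\|D\varphi_tv\|^{-2}dt<+\infty$. If $v\notin G_+(x)$, then $\int_{-\infty}^0\|D\varphi_tv\|^{-2}dt<+\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $Q$ is non-decreasing and $|Q|\leq\|\eta_t\|\,\|\xi_t\|$. So, where $Q\neq0$,
$$\frac d{dt}\Big(-\frac1Q\Big)\geq\frac{c_0\|\eta_t\|^2}{Q^2}\geq\frac{c_0}{\|\xi_t\|^2}.$$
Integrating gives (a).

For $T>0$, let $b_T(\eta,\eta')=\int_0^TH_{pp}(B_t\eta,B_t\eta')\,dt$. This form is positive definite, and we view it as a symmetric map from $T^*_{\pi(x)}M$ to $T_{\pi(x)}M$. By \eqref{E5}, the subspace $D\varphi_{-T}V(\varphi_Tx)=\{\xi_T=0\}$ has equation $\eta=-b_T^{-1}\xi$. It converges to $G_-(x)=\{\eta=0\}$, so $b_T^{-1}\to0$.

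If $v\notin G_-(x)$, then $\eta_0\neq0$ and $Q(T)=Q(0)+b_T(\eta_0,\eta_0)\to+\infty$. Now (a) gives the first half of (b). The second half follows by reversing time.
\end{proof}

\subsection{Lagrangian coverings}
The following lemma is due to Arnol'd when $M=\T^d$, see \cite{He}.

\begin{lemma}\label{Lcov}
Let $\Lc\subset T^*M$ be a closed connected $C^1$ Lagrangian submanifold that is transverse to $V$. Then $\pi_{|\Lc}$ is a covering map. If $\pi^*:H^1(M,\R)\to H^1(\Lc,\R)$ is onto, then $\Lc$ is a graph.
\end{lemma}

\begin{proof}
The map $\pi_{|\Lc}$ is a local diffeomorphism from a compact manifold, so it is a finite covering. Under the additional hypothesis, $\lambda_{|\Lc}=\pi^*\beta+dw$ for a closed form $\beta$ on $M$ and a function $w$ on $\Lc$.

The set of pairs $(x,x')$ of distinct points of $\Lc$ with $\pi(x)=\pi(x')$ is a finite covering of $M$. If it were non-empty, the function $w(x)-w(x')$ would have a critical point on it. At such a point the covectors $x$ and $x'$ are equal, a contradiction.
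\end{proof}

A finite connected covering of $\T^d$ induces an isomorphism in real cohomology, so the additional hypothesis always holds for $M=\T^d$.

\subsection{Proof of theorem \ref{TC}}
Let $x\in\Lc$, and work in a chart at $x$. Let $v$ be a limit of unit vectors $(x_n-x_n')/|x_n-x_n'|$, where $x_n\neq x_n'$ belong to $\Lc$ and tend to $x$. Since $\varphi_t$ is $C^1$, we have $\|D\varphi_tv\|\leq\ell(t)\|v\|$ for every $t$. By the hypothesis and lemma \ref{LQ}(b), $v\in G_-(x)$.

Let $G_-(x)$ be the graph of the symmetric matrix $S$. By compactness of the unit sphere, for every $\epsilon>0$, any two points $(q,p)$, $(q',p')$ of $\Lc$ that are close enough to $x$ satisfy
\begin{equation}\label{E6}
|p-p'-S(q-q')|\leq\epsilon\,|q-q'|.
\end{equation}
So $\pi_{|\Lc}$ is injective near $x$, and it is open by invariance of domain. Hence $\Lc$ is locally the graph of a continuous map $q\mapsto p(q)$.

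By \eqref{E6}, applied at every point of $\Lc$, this map is strictly differentiable everywhere, with symmetric derivative. A map that is strictly differentiable everywhere is $C^1$. So $\Lc$ is $C^1$, Lagrangian and transverse to $V$, and lemma \ref{Lcov} concludes.\qed

\subsection{Proof of theorem \ref{TD}}
It is enough to show that $T_x\Lc$ equals $G_-(x)$ or $G_+(x)$ for $x$ in a dense subset of $\Lc$. Indeed, $T_x\Lc$ depends continuously on $x$ and the angle between $G_\pm$ and $V$ is bounded from below. So $\Lc$ is then Lagrangian and transverse to $V$ everywhere, and lemma \ref{Lcov} applies.

Assume (i). By lemma \ref{LQ}(b), $T_x\Lc\subset G_-(x)\cup G_+(x)$ on a dense set. A linear space contained in the union of two subspaces is contained in one of them, and all three have dimension $d$.

Assume (ii). Let $x$ be a point where the growth is sublinear, and let $v\in T_x\Lc$. Then $\|\xi_t\|=o(|t|)$, so
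$$T\int_T^{+\infty}\|\xi_t\|^{-2}dt\to+\infty\quad\text{and}\quad T\int_{-\infty}^{-T}\|\xi_t\|^{-2}dt\to+\infty\qquad\text{as }T\to+\infty.$$
By lemma \ref{LQ}(a), the positive parts of $Q(T)$ and of $-Q(-T)$ are $o(T)$. Hence
\begin{equation}\label{E7}
c_0\int_{-T}^T\|\eta_t\|^2dt\leq Q(T)-Q(-T)=o(T).
\end{equation}

Let $E_x=\eta(T_x\Lc)$, so that $B_t(x)E_x=E_{\varphi_tx}$. The set $I=\{x\in\Lc;\ E_x\neq\{0\}\}$ is measurable and invariant. For $x\in I$, put
$$w(x,t)=\min\big\{1,\ \|B_t(x)_{|E_x}\|^2\big\}.$$
Applying \eqref{E7} to a basis of $T_x\Lc$, we get $\frac1T\int_{-T}^Tw(x,t)\,dt\to0$ for $\mu$-almost every $x\in I$.

On the other hand, $B_{-t}(\varphi_tx)$ is the inverse of $B_t(x)$, so $w(x,t)+w(\varphi_tx,-t)\geq1$. We integrate over $I\times[0,T]$ and use the invariance of $\mu$:
$$\mu(I)\leq\int_I\Big(\frac1T\int_{-T}^Tw(x,t)\,dt\Big)d\mu(x).$$
The right-hand side tends to $0$ by dominated convergence. So $\mu(I)=0$, which means that $T_x\Lc=G_-(x)$ for $\mu$-almost every $x$. These points are dense because $\mu$ has full support.\qed

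\end{document}
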